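\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremnonum}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\mon}{mon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\rk}{rk}
\newcommand{\rrk}{\operatorname{\overline{rk}}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\LL}{\mathcal{L}}
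\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ser}[1]{(\!(#1)\!)}

\begin{document}

\title{A Hanna Neumann Inequality for Quiver Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ``$\theta$-rank'' of a quiver representation is the largest value that an integral weight $\theta$ takes on a subrepresentation. We prove that for every quiver, every weight and every field, the $\theta$-rank is submultiplicative on pointwise tensor products of representations whose maps are injective. For one particular weight, and for representations which come from finite sets, this is the strengthened Hanna Neumann conjecture proved by Friedman and Mineyev. The proof writes each $\theta$-rank as a sum of dimensions of weak tensor functors. We deduce that the $\theta$-ranks of tensor powers are eventually given by an exponential polynomial. Over an algebraically closed field of characteristic $0$, its growth rate is computed by rank functors in the sense of Kinser. We also show that the first $L^2$-Betti number is submultiplicative on arbitrary modules over the group algebra of a free group.
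\end{abstract}
\maketitle

\section{Introduction}\label{introsect}

Let $K$ be any field, and write $\rep(Q)$ for the finite dimensional representations of a quiver $Q$ over $K$. Taking tensor products at each vertex and each arrow makes $\rep(Q)$ a tensor category, and the Clebsch--Gordan problem asks what $V\otimes W$ looks like, given $V$ and $W$. When the relevant indecomposables can be listed, one may hope for a complete answer \cite{Her05,Her09,KS}. For a wild quiver there is no such list. Kinser \cite{Kin08} proposed looking instead for numerical invariants of $V\otimes W$ which are controlled by the same invariants of the factors. His \textbf{rank functors} are additive tensor functors to vector spaces. Their dimensions are multiplicative, and they describe the representation ring of a rooted tree modulo nilpotent elements \cite{Kin10}.

The invariants used in the study of stability are of another kind. For a weight $\theta\in\Z^{Q_0}$, put $\theta(U)=\sum_x\theta_x\dim U_x$, and define the \textbf{$\theta$-rank} of $V$ by
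\[
r_\theta(V):=\max\{\theta(U)\mid U\subseteq V\text{ a subrepresentation}\}.
\]
Up to a sign convention, $V$ is $\theta$-semistable in the sense of King \cite{King} when $\theta(V)=r_\theta(V)=0$. The function $\theta\mapsto r_\theta(V)$ is the tropical $F$-polynomial of $V$ \cite{Fei}, and it determines the Harder--Narasimhan polygon of $V$ for every slope function. These numbers are not multiplicative. We will see that they are all \emph{sub}multiplicative on the category $\mon(Q)$ of \textbf{monomorphic} representations, those in which every arrow acts injectively. This category contains all systems of subspaces and all local systems on $Q$.

For example, let $Q$ have three parallel arrows and let $\theta=(2,-1)$. A monomorphic representation is a triple $A$ of injective maps $A_1,A_2,A_3\colon V_0\to V_1$, and
\[
r_\theta(A)=\max_{U\subseteq V_0}\bigl(2\dim U-\dim(A_1U+A_2U+A_3U)\bigr).
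\]
The claim is that the triple $(A_i\otimes B_i)$ has $\theta$-rank at most $r_\theta(A)\,r_\theta(B)$, however large the spaces are. Our main results are collected in the following statement.

\begin{theoremnonum}
Let $Q$ be any quiver, let $\theta\in\Z^{Q_0}$, and let $V,W\in\mon(Q)$.
\begin{enumerate}[(a)]
\item On $\mon(Q)$, the function $r_\theta$ is a finite sum of dimensions of weak tensor functors, and
\[
r_\theta(V\otimes W)\le r_\theta(V)\,r_\theta(W).
\]
(Theorem \ref{mainthm}, Corollary \ref{maincor})
\item There are polynomials $p_d\in\Q[t]$, for $1\le d\le r_\theta(V)$, such that $r_\theta(V^{\otimes n})=\sum_dp_d(n)\,d^n$ for all large $n$. (Theorem \ref{powerthm})
\item If $K$ is algebraically closed of characteristic $0$, then $\lim_n r_\theta(V^{\otimes n})^{1/n}$ is the largest value of $\dim E(V)$, where $E$ runs over the rank functors on $\mon(Q)$ with $\dim E\le r_\theta$. (Theorem \ref{growththm})
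\end{enumerate}
\end{theoremnonum}

Two cases of (a) are well known. If $Q$ is a tree, then for one choice of $\theta$ the $\theta$-rank is the global rank of \cite{Kin08}, and equality holds (Example \ref{treeeg}). The other case is the theorem of Friedman \cite{Fri} and Mineyev \cite{Min}, formerly the strengthened Hanna Neumann conjecture. It says that finitely generated subgroups $H,H'$ of a free group $F$ satisfy
\begin{equation}\label{shnceq}
\sum_{HgH'\in H\backslash F/H'}\rrk(H\cap gH'g^{-1})\le\rrk(H)\,\rrk(H'),\qquad \rrk:=\max(\rk-1,0).
\end{equation}
Friedman's sheaves on a graph are representations of a bipartite quiver, and his ``maximum excess'' is $r_\theta$ for one weight. In this language, \eqref{shnceq} is (a) for that weight and for linearizations of immersions of finite graphs. Jaikin-Zapirain \cite{JZ17} gave another proof, which also covers free pro-$p$ groups, by treating \eqref{shnceq} as an inequality for the first $L^2$-Betti number of a tensor product of modules. His method has been extended to surface groups and limit groups \cite{AJ,FM}. Shomroni \cite{Sho} recently proved a linear analogue of \eqref{shnceq} under a finite dimensionality hypothesis. As far as we know, (a) is new for two arbitrary monomorphic representations even with Friedman's weight, and no version for general weights was known. Theorem \ref{modulethm} gives the resulting inequality for any two $K[F]$-modules. For the external tensor product, which lives on a product quiver, see the semistability results of \cite{DDR}.

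The proof of (a) combines two earlier ideas. Mineyev, and Dicks in his simplification \cite{Dic}, use an order on $F$ to select edges of a graph which count the reduced rank and behave well in fiber products. We replace these edges by a space of leading coefficients of Malcev--Neumann series (Section \ref{constructionsect}). To see that this space behaves well in tensor products, we contract one factor against a compatible family of covectors, as Kinser does for the global rank \cite[\S6]{Kin08} (Section \ref{tensorsect}). Parts (b) and (c) are proved in Section \ref{powersect}, and Section \ref{applicationsect} has applications to tensor product multiplicities and to free groups.

\section{Definitions}\label{defssect}

A quiver $Q=(Q_0,Q_1,t,h)$ is finite unless we say otherwise, and may have oriented cycles. An arrow $a$ goes from $ta$ to $ha$, and $V_p$ is the linear map that a representation $V$ assigns to a path $p$. The tensor product is given by $(V\otimes W)_x=V_x\otimes W_x$ and $(V\otimes W)_a=V_a\otimes W_a$. Its unit $\id$ has $K$ at each vertex and the identity on each arrow. The full subcategory $\mon(Q)$ contains $\id$ and is closed under $\oplus$, $\otimes$ and subrepresentations.

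\subsection{Weights}
We write $\varepsilon_x$ for the weight which is $1$ at $x$ and $0$ elsewhere. Taking $U=0$ shows that $r_\theta\ge0$, and $r_\theta=0$ if no entry of $\theta$ is positive.

\begin{example}\label{treeeg}
Let $Q$ be a tree, and let
\[
\theta(U)=\sum_{x\in Q_0}\dim U_x-\sum_{a\in Q_1}\dim U_{ha}=\dim\Hom(\id,U)-\dim\Ext^1(\id,U).
\]
The global rank $r_Q(V)$ is the multiplicity of $\id$ as a summand of $V$ \cite[\S5]{Kin08}. If $V$ is monomorphic, then every nonzero morphism $\id\to V$ splits (use Lemma \ref{extendlemma} below), so $\dim\Hom(\id,V)=r_Q(V)$. Hence $\theta(U)\le r_Q(V)$ for all $U\subseteq V$. Since $\theta(\id)=1$, we get $r_\theta(V)=r_Q(V)$.
\end{example}

\begin{example}\label{subspaceeg}
Let $Q$ have arrows $1\to0$, $2\to0$, $3\to0$, and let $\theta=\varepsilon_1+\varepsilon_2+\varepsilon_3-\varepsilon_0$. Let $X$ consist of three distinct lines in a plane. Then $r_\theta(\id)=2$ and $r_\theta(X)=1$. For $n\ge2$ the three lines of $X^{\otimes n}$ are independent, so $r_\theta(X^{\otimes n})=0$.
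\end{example}

\begin{example}\label{kerneleg}
For a single arrow $a$ and $\theta=\varepsilon_{ta}-\varepsilon_{ha}$, we have $r_\theta(V)=\dim\ker V_a$. Thus $r_\theta(\id)=0$, while $r_\theta(\id\otimes W)>0$ if $W$ is not monomorphic. So the main inequality needs the injectivity hypothesis.
\end{example}

\subsection{Weak rank functors}
A \textbf{rank functor} on $\mon(Q)$ is an additive functor $E$ to finite dimensional vector spaces, with isomorphisms $E(\id)\cong K$ and $E(V\otimes W)\cong E(V)\otimes E(W)$ which are natural and respect associativity and commutativity.

Fix a vertex $x$. A \textbf{subfunctor at $x$} chooses a subspace $\LL V\subseteq V_x$ for each $V$, so that $\varphi_x(\LL V)\subseteq\LL V'$ for each morphism $\varphi\colon V\to V'$. Applying this to inclusions and projections gives $\LL(V\oplus W)=\LL V\oplus\LL W$.

\begin{definition}
A subfunctor $\LL$ at $x$ on $\mon(Q)$ is a \textbf{weak rank functor} if
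\begin{equation}\label{weakeq}
\LL(V\otimes W)\subseteq\LL V\otimes\LL W\qquad\text{for all }V,W\in\mon(Q).
\end{equation}
A \textbf{weak rank function} is a finite sum $f=\sum_i\dim\LL_i$, where the $\LL_i$ are weak rank functors, possibly at different vertices.
\end{definition}

If $\LL$ is not zero, then taking $W=\id$ in \eqref{weakeq} shows that $\LL\id=K$. So $\LL$ is a weak tensor functor in the sense of \cite{Kin08}, and it is a rank functor if equality always holds in \eqref{weakeq}.

\begin{lemma}\label{criterionlemma}
A subfunctor $\LL$ at $x$ on $\mon(Q)$ is a weak rank functor if and only if
\[
(1\otimes\psi)\bigl(\LL(V\otimes W)\bigr)\subseteq\LL V\qquad\text{for all }V,W\in\mon(Q)\text{ and }\psi\in W_x^*.
\]
\end{lemma}
\begin{proof}
The condition says that $\LL(V\otimes W)\subseteq\LL V\otimes W_x$, so it is necessary. If it holds, then the isomorphism $V\otimes W\cong W\otimes V$ also gives $\LL(V\otimes W)\subseteq V_x\otimes\LL W$. These two spaces intersect in $\LL V\otimes\LL W$.
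\end{proof}

\begin{prop}\label{weakprop}
Let $f$ be a weak rank function and $V,W\in\mon(Q)$. Then $f(V\oplus W)=f(V)+f(W)$ and $f(V\otimes W)\le f(V)f(W)$. In characteristic $0$ we also have $f(S^\lambda V)\le\dim S^\lambda(K^{f(V)})$ for every Schur functor $S^\lambda$ with $|\lambda|\ge1$.
\end{prop}
\begin{proof}
Additivity holds for each $\LL_i$, and $f(V\otimes W)\le\sum_i\dim\LL_iV\cdot\dim\LL_iW\le f(V)f(W)$. In characteristic $0$ we have $S^\lambda V=eV^{\otimes k}$, where $k=|\lambda|$ and $e$ is an idempotent in the group algebra of the symmetric group. Hence $\LL_i(S^\lambda V)\subseteq e(\LL_iV)^{\otimes k}=S^\lambda(\LL_iV)$. Finally, $\bigoplus_iS^\lambda(\LL_iV)$ embeds in $S^\lambda(\bigoplus_i\LL_iV)$.
\end{proof}

\subsection{Series over ordered groups}\label{seriessect}
An \textbf{ordered group} is a group $G$ with a total order which is invariant under both left and right multiplication. For a finite dimensional vector space $M$, let $M\ser G$ be the set of formal sums $z=\sum_gz(g)\,g$ with $z(g)\in M$ and with well-ordered support. We use three classical facts (see \cite{Neu} and \cite[\S\S6,\,14]{Lam}).
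\begin{enumerate}[(a)]
\item Every free group can be ordered.
\item If $A,B\subseteq G$ are well-ordered, then so is $AB$, and each element of $G$ has only finitely many factorizations $ab$ with $a\in A$ and $b\in B$.
\item $D:=K\ser G$ is a division ring.
\end{enumerate}
We regard $M\ser G=D\otimes_KM$ as a left vector space over $D$. For a $D$-subspace $P\subseteq M\ser G$, its space of \textbf{leading coefficients} is
\[
\lc(P):=\{z(1)\mid z\in P\text{ and }z(g)=0\text{ for all }g<1\}\subseteq M.
\]

\begin{lemma}\label{lclemma}
We have $\dim_K\lc(P)=\dim_DP$.
\end{lemma}
\begin{proof}
Choose $z_1,\dots,z_k\in P$, supported on elements $\ge1$, such that the $z_i(1)$ form a basis of $\lc(P)$. Given $a_1,\dots,a_k\in D$, not all zero, let $g$ be the least element in the union of their supports. The coefficient of $g$ in $\sum a_iz_i$ is $\sum a_i(g)z_i(1)\ne0$. Hence $k\le\dim_DP$.

Now choose a linear map $\pi\colon M\to K^k$ which is injective on $\lc(P)$. Applied to coefficients, it gives a $D$-linear map $P\to D^k$. If $z\in P$ is nonzero and $g$ is the least element of its support, then $z(g)=(g^{-1}z)(1)$ lies in $\lc(P)$, so $\pi(z(g))\ne0$. Thus $P$ embeds in $D^k$.
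\end{proof}

\section{Construction of the Leading Coefficient Functor}\label{constructionsect}

Our first step is to realize a $\theta$-rank as the dimension of a kernel over $D$. We begin with bipartite quivers.

\begin{definition}\label{systemdef}
Let $\Gamma$ be a quiver with finite vertex set $I\sqcup J$ and at most countably many arrows, each going from $I$ to $J$. A \textbf{labelling} assigns to each arrow $e$ an element $\gamma_e$ of an ordered group $G$. Its \textbf{cover} $\widetilde\Gamma$ has vertex set $(I\sqcup J)\times G$, and an arrow
\[
(e,g)\colon(te,g)\to(he,g\gamma_e)
\]
for each $e$ and each $g\in G$. The labelling is \textbf{free} if
\begin{enumerate}[(a)]
\item the set of labels is well-ordered, and each label is used finitely many times;
\item the underlying graph of $\widetilde\Gamma$ is a forest.
\end{enumerate}
\end{definition}

Every such $\Gamma$ has a free labelling. Order the free group on $a,b$ so that $a>1$, and give the $n$th arrow the label $a^nba^n$. These labels increase with $n$, so (a) holds. In a reduced word in the labels no letter $b^{\pm1}$ cancels, so the labels are a basis of the subgroup they generate. A cycle in $\widetilde\Gamma$ would give a nonempty reduced word in them equal to $1$, so (b) holds.

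Fix a free labelling. For a representation $V$ of $\Gamma$, define
\[
\partial_V\colon\bigoplus_{i\in I}V_i\ser G\to\bigoplus_{j\in J}V_j\ser G,\qquad
(\partial_Vz)_j(k)=\sum_{he=j}V_e\,z_{te}(k\gamma_e^{-1})\quad(k\in G).
\]
In bases, $\partial_V$ is right multiplication by the matrix $\sum_eV_e\gamma_e$, which has entries in $D$ by (a). So the sums above have finitely many nonzero terms, and $\partial_V$ is $D$-linear. Put
\[
Z(V):=\ker\partial_V,\qquad\delta(V):=\sum_{i\in I}\dim V_i-\sum_{j\in J}\dim V_j.
\]

For finitely many arrows with independent labels, the next proposition follows from the formula for noncommutative rank in \cite{FR} and Lewin's theorem \cite{Lew} that $D$ contains the free field. Related formulas appear in \cite{CB,Fei,Fri}. We give a direct proof of the version we need.

\begin{prop}\label{nullityprop}
For a free labelling, $\dim_DZ(V)$ is the maximum of $\delta(U)$ over all subrepresentations $U\subseteq V$.
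\end{prop}
\begin{proof}
For every $U\subseteq V$ we have $Z(U)\subseteq Z(V)$ and $\dim_DZ(U)\ge\delta(U)$, with equality when $\partial_U$ is surjective. So it is enough to find $U$ such that $Z(U)=Z(V)$ and $\partial_U$ is surjective.

For $i\in I$, let $U_i$ be the span of all coefficients $z_i(g)$ with $z\in Z(V)$ and $g\in G$. For $j\in J$, let $U_j=\sum_{he=j}V_e(U_{te})$. This is a subrepresentation with $Z(U)=Z(V)$. Every $D$-linear functional on $\bigoplus_jU_j\ser G$ has the form
\[
w\mapsto\sum_{j\in J}\ \sum_{k,l\in G}\langle y_j(l),w_j(k)\rangle\,kl,\qquad y_j\in U_j^*\ser G.
\]
Suppose that this functional kills the image of $\partial_U$. We must show that $y=0$. Evaluate it on $\partial_U(u\cdot1)$ for $u\in U_i$, and take the coefficient of $g^{-1}$. This gives
\begin{equation}\label{sourceeq}
\sum_{te=i}\bigl\langle y_{he}\bigl((g\gamma_e)^{-1}\bigr),V_eu\bigr\rangle=0\qquad(i\in I,\ u\in U_i,\ g\in G).
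\end{equation}

Now take $z\in Z(V)$, and define a function on the arrows of $\widetilde\Gamma$ by
\[
\phi(e,g):=\bigl\langle y_{he}\bigl((g\gamma_e)^{-1}\bigr),V_e\,z_{te}(g)\bigr\rangle\in K.
\]
If $\phi(e,g)\ne0$, then $1=g\cdot\gamma_e\cdot(g\gamma_e)^{-1}$ is a factorization into an element of the support of $z$, a label, and an element of the support of $y$. These three sets are well-ordered, so $\phi$ has finite support by fact (b) of Section \ref{seriessect}. The sum of $\phi$ over the arrows at a vertex $(i,g)$ is zero, by \eqref{sourceeq}. Its sum over the arrows at a vertex $(j,k)$ is $\langle y_j(k^{-1}),(\partial_Vz)_j(k)\rangle=0$. So the arrows on which $\phi\ne0$ form a finite forest with no leaves, and therefore $\phi=0$.

Finally, let $e$ be an arrow and $l,k\in G$. Put $g=(\gamma_el)^{-1}$, and apply what we just proved to $gk^{-1}z\in Z(V)$, whose coefficient at $g$ is $z(k)$. We get $\langle y_{he}(l),V_ez_{te}(k)\rangle=0$. The vectors $V_ez_{te}(k)$ with $he=j$ span $U_j$, so $y_j(l)=0$ for all $j$ and $l$.
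\end{proof}

Now let $Q$ be any quiver, $\theta$ a weight and $x$ a vertex. Choose finite sets $I,J$, a map $\alpha\colon I\sqcup J\to Q_0$ and an element $i_0\in I$ such that
\[
\theta=\sum_{i\in I}\varepsilon_{\alpha(i)}-\sum_{j\in J}\varepsilon_{\alpha(j)},\qquad\alpha(i_0)=x.
\]
This is always possible, because the two sums may share terms. Let $\Gamma$ have one arrow $e\colon i\to j$ for each path $p(e)$ in $Q$ from $\alpha(i)$ to $\alpha(j)$, trivial paths included, and fix a free labelling. A representation $V$ of $Q$ pulls back to a representation $\alpha^*V$ of $\Gamma$, with the space $V_{\alpha(s)}$ at a vertex $s$ and the map $V_{p(e)}$ on an arrow $e$. Pullback commutes with tensor products and preserves monomorphic representations.

\begin{definition}
The \textbf{leading coefficient functor} of $(\theta,x)$ is
\[
\LL_{\theta,x}V:=\lc\bigl(\{z_{i_0}\mid z\in Z(\alpha^*V)\}\bigr)\subseteq V_x,\qquad V\in\rep(Q).
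\]
\end{definition}

This subspace may depend on the choices made above, but its dimension does not.

\begin{prop}\label{dimprop}
The assignment $\LL_{\theta,x}$ is a subfunctor at $x$ on $\rep(Q)$, and
\[
\dim\LL_{\theta,x}V=r_\theta(V)-r_{\theta-\varepsilon_x}(V).
\]
\end{prop}
\begin{proof}
A morphism $V\to V'$, applied to coefficients, sends $Z(\alpha^*V)$ to $Z(\alpha^*V')$ and does not enlarge supports. So $\LL_{\theta,x}$ is a subfunctor.

We claim that $\dim_DZ(\alpha^*V)=r_\theta(V)$. A subrepresentation $T\subseteq V$ gives $\alpha^*T\subseteq\alpha^*V$ with $\delta(\alpha^*T)=\theta(T)$. Conversely, given $U\subseteq\alpha^*V$, let $T\subseteq V$ be the subrepresentation generated by the spaces $U_i$ for $i\in I$. Then $U_i\subseteq T_{\alpha(i)}$. Since all paths occur in $\Gamma$, we also have
\[
T_{\alpha(j)}=\sum_{he=j}V_{p(e)}(U_{te})\subseteq U_j\qquad(j\in J).
\]
Hence $\delta(U)\le\theta(T)$, and the claim follows from Proposition \ref{nullityprop}.

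Deleting $i_0$ from $\Gamma$ leaves a freely labelled quiver of the same kind for the weight $\theta-\varepsilon_x$. By the claim, $\{z\in Z(\alpha^*V)\mid z_{i_0}=0\}$ has dimension $r_{\theta-\varepsilon_x}(V)$. So the image of $z\mapsto z_{i_0}$ has dimension $r_\theta(V)-r_{\theta-\varepsilon_x}(V)$, and Lemma \ref{lclemma} finishes the proof.
\end{proof}

\begin{example}
In Example \ref{subspaceeg}, take $I=\{1,2,3\}$, $J=\{0\}$ and $x=1$. For subspaces $V_1,V_2,V_3\subseteq V_0$, the equation defining $Z(\alpha^*V)$ is $z_1\gamma_1+z_2\gamma_2+z_3\gamma_3=0$, and we find
\[
\LL_{\theta,1}V=V_1\cap(V_2+V_3).
\]
This is not a rank functor, since it is a line on $X$ and zero on $X\otimes X$. For the weight $\varepsilon_1+\varepsilon_2-\varepsilon_0$, the same calculation gives the rank functor $V_1\cap V_2$.
\end{example}

\section{Tensor Product and the Leading Coefficient Functor}\label{tensorsect}

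The set of all subrepresentations of $V\otimes W$ is hard to compare with those of $V$ and $W$. The leading coefficients, on the other hand, can be compared directly.

\begin{theorem}\label{mainthm}
For all $V\in\rep(Q)$ and $W\in\mon(Q)$, we have
\[
\LL_{\theta,x}(V\otimes W)\subseteq\LL_{\theta,x}V\otimes W_x.
\]
In particular, $\LL_{\theta,x}$ is a weak rank functor on $\mon(Q)$.
\end{theorem}

Injectivity enters the proof through the following lemma.

\begin{lemma}\label{extendlemma}
Let $T$ be a quiver, possibly infinite, whose underlying graph is a forest, and let $W$ be a monomorphic representation of $T$. For any vertex $s$ and any $\psi\in W_s^*$, there is a morphism $W\to\id$ whose component at $s$ is $\psi$.
\end{lemma}
\begin{proof}
We need covectors $\psi_u\in W_u^*$ with $\psi_s=\psi$ and $\psi_{ta}=\psi_{ha}\circ W_a$ for all arrows $a$. Use zero outside the component of $s$, and inside it proceed by induction on the distance from $s$. A vertex $u\ne s$ is joined by exactly one arrow $a$ to a vertex closer to $s$, and every arrow of the component arises once in this way. If $u=ta$, the equation defines $\psi_u$. If $u=ha$, it can be solved for $\psi_u$ because $W_a$ is injective.
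\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $v\in\LL_{\theta,x}(V\otimes W)$. Then $v=z_{i_0}(1)$ for some $z\in Z(\alpha^*(V\otimes W))$ such that $z_{i_0}$ is supported on elements $\ge1$. Given $\psi\in W_x^*$, we must show that $(1\otimes\psi)v\in\LL_{\theta,x}V$.

Pull $\alpha^*W$ back to the forest $\widetilde\Gamma$. Lemma \ref{extendlemma} provides covectors $\psi_{s,g}\in W_{\alpha(s)}^*$, one for each vertex $(s,g)$ of $\widetilde\Gamma$, such that
\[
\psi_{i_0,1}=\psi\qquad\text{and}\qquad\psi_{te,g}=\psi_{he,g\gamma_e}\circ W_{p(e)}.
\]
Define $z'_i(g):=(1\otimes\psi_{i,g})\,z_i(g)\in V_{\alpha(i)}$. The support of $z_i'$ lies in that of $z_i$, so it is well-ordered. For $j\in J$ and $k\in G$ we compute
\[
\begin{split}
(\partial z')_j(k)&=\sum_{he=j}\bigl(V_{p(e)}\otimes\psi_{te,k\gamma_e^{-1}}\bigr)\,z_{te}(k\gamma_e^{-1})\\
&=(1\otimes\psi_{j,k})\sum_{he=j}\bigl(V_{p(e)}\otimes W_{p(e)}\bigr)\,z_{te}(k\gamma_e^{-1})
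=(1\otimes\psi_{j,k})\,(\partial z)_j(k)=0.
\end{split}
\]
Thus $z'\in Z(\alpha^*V)$. The series $z'_{i_0}$ is supported on elements $\ge1$, and $z'_{i_0}(1)=(1\otimes\psi)v$. So this vector lies in $\LL_{\theta,x}V$. The last statement follows from Lemma \ref{criterionlemma}.
\end{proof}

\begin{corollary}\label{maincor}
For every $\theta\in\Z^{Q_0}$, the $\theta$-rank is a weak rank function. Hence, for $V,W\in\mon(Q)$,
\[
r_\theta(V\otimes W)\le r_\theta(V)\,r_\theta(W).
\]
The same inequality holds for each of the differences $r_\theta-r_{\theta-\varepsilon_x}$.
\end{corollary}
\begin{proof}
Let $\theta^0$ be obtained from $\theta$ by replacing its positive entries with $0$. Choose vertices $x_1,\dots,x_m$ such that the weights $\theta^i:=\theta^{i-1}+\varepsilon_{x_i}$ end at $\theta^m=\theta$. Since $r_{\theta^0}=0$, Proposition \ref{dimprop} gives
\begin{equation}\label{sumeq}
r_\theta(V)=\sum_{i=1}^m\dim\LL_{\theta^i,x_i}V\qquad(V\in\rep(Q)).
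\end{equation}
Now apply Theorem \ref{mainthm} and Proposition \ref{weakprop}, to this sum and to a single $\LL_{\theta,x}$.
\end{proof}

With only one monomorphic factor, we still get a tensor product theorem for slopes.

\begin{corollary}\label{conecor}
Let $V\in\rep(Q)$ and $W\in\mon(Q)$. Then $r_\theta(V\otimes W)\le r_\theta(V)\cdot\max_x\dim W_x$ for every $\theta$. Consequently, the dimension vector of each subrepresentation of $V\otimes W$ is a nonnegative rational combination of dimension vectors of subrepresentations of $V$.
\end{corollary}
\begin{proof}
The inequality follows from \eqref{sumeq} and Theorem \ref{mainthm}. If the dimension vector of $U\subseteq V\otimes W$ were outside the indicated cone, Farkas' lemma would give an integral weight with $r_\theta(V)=0$ and $\theta(U)>0$. This contradicts the inequality.
\end{proof}

\begin{remark}
Duality exchanges subrepresentations with quotients, so the maximum of $\theta$ over quotients is submultiplicative on representations whose maps are all surjective. Note also that Corollary \ref{maincor} is not homogeneous in $\theta$, and that integrality is essential. For a quiver with one vertex and $\theta=1/2$, it fails for $V=W=\id$.
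\end{remark}

\section{Tensor Powers}\label{powersect}

In this section $f=\sum_i\dim\LL_i$ is any weak rank function, for instance $r_\theta$, and $V\in\mon(Q)$. The inclusions \eqref{weakeq} contain more information than the inequality derived from them, and we use this to describe the sequence $f(V^{\otimes n})$. Counting initial words by means of Higman's lemma is a method of Sam and Snowden \cite{SS17}.

\begin{theorem}\label{powerthm}
Let $m=\max_i\dim\LL_iV$, so that $m\le f(V)$ and $m\le\max_x\dim V_x$. There are polynomials $p_1,\dots,p_m\in\Q[t]$ such that
\[
f(V^{\otimes n})=\sum_{d=1}^mp_d(n)\,d^n\qquad\text{for all large }n.
\]
In particular, the \textbf{growth rate} $\lim_nf(V^{\otimes n})^{1/n}$ exists and is an integer.
\end{theorem}
\begin{proof}
We may assume that $f=\dim\LL$. Choose an ordered basis of $\LL V$, and call its $m$ elements letters. By \eqref{weakeq}, $\LL(V^{\otimes n})$ lies in $(\LL V)^{\otimes n}$, which has a basis consisting of the words of length $n$. The \emph{initial word} of a nonzero tensor is the lexicographically first word which occurs in it. Let $\Lambda$ consist of the empty word and the initial words of all nonzero elements of all $\LL(V^{\otimes n})$. Then $\Lambda$ has exactly $f(V^{\otimes n})$ words of length $n$.

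The set $\Lambda$ is closed under deleting a letter. Indeed, let $w$ be the initial word of $v\in\LL(V^{\otimes n})$, with $n\ge2$. Contract the $k$th factor of $v$ against the coordinate function of the letter $w_k$. The result has as initial word $w$ with its $k$th letter deleted. It lies in $\LL(V^{\otimes(n-1)})$ by Lemma \ref{criterionlemma}, since permutations of the factors are automorphisms of $V^{\otimes n}$.

By Higman's lemma \cite{Hig}, a set of words over a finite alphabet has finitely many minimal elements for the subsequence order. So there are words $u_1,\dots,u_s$ such that $w\in\Lambda$ if and only if no $u_j$ is a subsequence of $w$. Define the state of $w$ to be $(k_1,\dots,k_s)$, where $k_j$ is the length of the longest prefix of $u_j$ which is a subsequence of $w$. There are finitely many states, and the state decides whether $w\in\Lambda$. Appending a letter changes the state in a way that depends only on the state and the letter, and it never decreases any $k_j$.

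Let $A$ be the matrix which counts the letters leading from one state to another. For a suitable order on the states, $A$ is triangular with diagonal entries in $\{0,1,\dots,m\}$. The number $f(V^{\otimes n})$ is the sum of a fixed set of entries of $A^n$, so it has the stated form. The growth rate is the largest $d$ with $p_d\ne0$, or $0$ if there is none.
\end{proof}

\begin{example}
The polynomials need not be constant. In Example \ref{subspaceeg}, take $V=\id\oplus X$. Then $V^{\otimes n}$ is the sum of $\id$, of $n$ copies of $X$, and of higher powers of $X$, so $r_\theta(V^{\otimes n})=n+2$. The growth rate is $1$. This is the dimension of $V_1\cap V_2$, the value of a rank functor.
\end{example}

The last observation is a general phenomenon. The next theorem is in the spirit of Strassen's asymptotic spectra \cite{Str}, with rank functors as the spectral points.

\begin{theorem}\label{growththm}
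Let $K$ be algebraically closed of characteristic $0$. Then
\[
\lim_{n\to\infty}f(V^{\otimes n})^{1/n}=\max_E\ \dim E(V),
\]
where $E$ runs over the rank functors on $\mon(Q)$ such that $\dim E(Y)\le f(Y)$ for all $Y\in\mon(Q)$. (The maximum is $0$ if there are none.)
\end{theorem}

We first find the subspace which will serve as $E(V)$. The argument uses the standard passage from symmetric group representations to determinantal ideals, as in the theory of twisted commutative algebras \cite{SS19}.

\begin{lemma}\label{subspacelemma}
Let $K$ be as in the theorem, and let $\LL$ be a weak rank functor at $x$ such that $\dim\LL(V^{\otimes n})$ has growth rate $d\ge1$. Then there is a subspace $N\subseteq V_x$ of dimension $d$ with $N^{\otimes n}\subseteq\LL(V^{\otimes n})$ for all $n\ge1$.
\end{lemma}
\begin{proof}
Put $M=V_x$ and $m=\dim M$, so $m\ge d$. Let $R=\Sym(M^*\otimes K^m)$ be the ring of polynomial functions on $\Hom_K(K^m,M)$. Write $G_\lambda$ for the irreducible representation of the symmetric group indexed by $\lambda$. Schur--Weyl duality and the Cauchy formula give
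\[
(M^*)^{\otimes n}=\bigoplus_\lambda S^\lambda M^*\otimes G_\lambda,\qquad
R_n=\bigoplus_\lambda S^\lambda M^*\otimes S^\lambda K^m,
\]
where $\lambda$ runs over the partitions of $n$ with at most $m$ rows. The annihilator $B_n\subseteq(M^*)^{\otimes n}$ of $\LL(V^{\otimes n})$ is stable under permutations. So $B_n=\bigoplus_\lambda B_\lambda\otimes G_\lambda$ for some subspaces $B_\lambda\subseteq S^\lambda M^*$. Let $\mathfrak b_n\subseteq R_n$ be spanned by the functions
\[
\varphi\mapsto\langle\xi,\varphi^{\otimes n}(v)\rangle,\qquad\xi\in B_n,\quad v\in(K^m)^{\otimes n}.
\]
Then $\mathfrak b_n=\bigoplus_\lambda B_\lambda\otimes S^\lambda K^m$. By \eqref{weakeq} we have $B_n\otimes M^*\subseteq B_{n+1}$, so $\mathfrak b=\bigoplus_{n\ge1}\mathfrak b_n$ is an ideal. A map $\varphi$ is a zero of $\mathfrak b$ exactly when its image $N$ satisfies $N^{\otimes n}\subseteq\LL(V^{\otimes n})$ for all $n\ge1$. It therefore suffices to find a zero of rank at least $d$.

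Suppose there is none, and let $\mathfrak a$ be the ideal generated by the $d\times d$ minors. By the Nullstellensatz, $\mathfrak a^c\subseteq\mathfrak b$ for some $c$. The summand $S^\lambda M^*\otimes S^\lambda K^m$ is irreducible under $GL(M)\times GL_m$, and it contains a nonzero product of minors whose sizes are the column lengths of $\lambda$ \cite{DEP}. Hence it lies in $\mathfrak a^{\lambda_d}$. So $B_\lambda=S^\lambda M^*$ whenever $\lambda_d\ge c$, and
\[
\dim\LL(V^{\otimes n})\le\sum_{\lambda_d<c}\dim S^\lambda M^*\cdot\dim G_\lambda.
\]
Each $\lambda$ in this sum has fewer than $cm$ boxes outside its first $d-1$ rows. If $d=1$, the sum is therefore empty for large $n$. If $d\ge2$, note that $\dim G_\lambda$ is at most the number of words of content $\lambda$, which is at most $n^{cm}(d-1)^n$. Both $\dim S^\lambda M^*$ and the number of $\lambda$ are bounded by polynomials in $n$. In either case the growth rate is at most $d-1$, a contradiction.
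\end{proof}

\begin{proof}[Proof of Theorem \ref{growththm}]
Let $d$ be the growth rate. Any $E$ as in the theorem satisfies
\[
(\dim E(V))^n=\dim E(V^{\otimes n})\le f(V^{\otimes n}),
\]
so $\dim E(V)\le d$. Assume that $d\ge1$. One of the functors $\LL=\LL_i$, at a vertex $x$, has growth rate $d$ on $V$. Take $N$ as in Lemma \ref{subspacelemma}. For $Y\in\mon(Q)$, let $E(Y)\subseteq Y_x$ be the span of all vectors
\begin{equation}\label{generatoreq}
(1\otimes\psi)\,\varphi_x(v),
\end{equation}
where $n\ge1$, $v\in N^{\otimes n}$, $W\in\mon(Q)$, $\psi\in W_x^*$, and $\varphi\colon V^{\otimes n}\to Y\otimes W$ is a morphism.

Composing $\varphi$ with morphisms out of $Y$ shows that $E$ is a subfunctor at $x$. By Lemma \ref{criterionlemma} we have $E\subseteq\LL$, so $\dim E\le f$. Taking $W=\id$ gives $N\subseteq E(V)$.

The tensor product of vectors of the form \eqref{generatoreq} for $Y$ and $Y'$ is a vector of the same form for $Y\otimes Y'$, obtained from $\varphi\otimes\varphi'$ and $\psi\otimes\psi'$. Hence $E(Y)\otimes E(Y')\subseteq E(Y\otimes Y')$. On the other hand, contracting a vector \eqref{generatoreq} for $Y\otimes Y'$ against a covector on $Y'_x$ gives a vector \eqref{generatoreq} for $Y$, with $W$ replaced by $Y'\otimes W$. So Lemma \ref{criterionlemma} gives the reverse inclusion. Thus $E$ is a rank functor with $\dim E(V)\ge d$.
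\end{proof}

\begin{remark}
The hypotheses on $K$ are used only in Lemma \ref{subspacelemma}. We have not proved Theorem \ref{growththm} in positive characteristic.
\end{remark}

\section{Applications of Weak Rank Functions}\label{applicationsect}

\subsection{Tensor product multiplicities}
Write $[Y:C]$ for the multiplicity of an indecomposable $C$ as a direct summand of $Y$. For any quiver, any weight, and $V,W\in\mon(Q)$, Corollary \ref{maincor} gives
\[
\sum_C\,[V\otimes W:C]\;r_\theta(C)\le r_\theta(V)\,r_\theta(W).
\]
For instance, if $r_\theta(V)=r_\theta(W)=1$, then at most one indecomposable summand of $V\otimes W$ has positive $\theta$-rank. No classification of indecomposables is needed for this, and the bound does not involve the dimensions of $V$ and $W$.

When $Q$ is a tree, weak rank functors are easier to find, and there are enough of them to isolate individual multiplicities.

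\begin{prop}\label{treeprop}
Let $Q$ be a tree, $C\in\rep(Q)$, and $V,W\in\mon(Q)$.
\begin{enumerate}[(a)]
\item The function $\dim\Hom(C,-)$ is a weak rank function. In particular,
\[
\dim\Hom(C,V\otimes W)\le\dim\Hom(C,V)\cdot\dim\Hom(C,W).
\]
\item If $C$ is indecomposable, there are $p_d\in\Q[t]$, for $1\le d\le\max_x\dim V_x$, such that $[V^{\otimes n}:C]=\sum_dp_d(n)\,d^n$ for all large $n$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{extendlemma}, each contraction $1\otimes\psi\colon V_x\otimes W_x\to V_x$ is a component of a morphism $V\otimes W\to V$. So every subfunctor at $x$ is a weak rank functor, by Lemma \ref{criterionlemma}. Choose a basis $c_1,\dots,c_m$ of $\bigoplus_xC_x$ with $c_i\in C_{x_i}$. Then
\[
\LL_iV:=\{\varphi(c_i)\mid\varphi\in\Hom(C,V)\text{ and }\varphi(c_j)=0\text{ for }j<i\}
\]
is a subfunctor at $x_i$, and $\dim\Hom(C,V)=\sum_i\dim\LL_iV$. This proves (a).

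For (b), take a left almost split morphism $C\to C'$ \cite[Ch.~V]{ARS}, and let $C''$ be its cokernel. For every $Y$, the sequence
\[
0\to\Hom(C'',Y)\to\Hom(C',Y)\to\Hom(C,Y)\to\Hom(C,Y)/\rad(C,Y)\to0
\]
is exact. Its last term has dimension $[Y:C]\cdot\dim(\End C/\rad\End C)$. Put $Y=V^{\otimes n}$, and apply (a) and Theorem \ref{powerthm} to the other three terms.
\end{proof}

\subsection{Modules over free groups}
Let $F$ be the free group on $x_1,\dots,x_r$. Order it, and put $D=K\ser F$. For a left $K[F]$-module $M$, define
\[
\beta(M):=\dim_D\Tor_1^{K[F]}(D,M)\in\{0,1,\dots,\infty\}.
\]
Since $D$ contains the universal division ring of fractions of $K[F]$ \cite{Lew}, this is the number denoted $\beta_1^{K[F]}(M)$ in \cite{JZ24}. For $K=\Q$, it is the first $L^2$-Betti number of $M$.

\begin{theorem}\label{modulethm}
Let $M$ and $M'$ be any $K[F]$-modules, and let $F$ act diagonally on $M\otimes_KM'$. Then, with the convention $0\cdot\infty=0$,
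\[
\beta(M\otimes_KM')\le\beta(M)\,\beta(M').
\]
\end{theorem}
\begin{proof}
Let $Q$ have sources $1,\dots,r$, a sink $0$, and two arrows $a_i,b_i\colon i\to0$ for each $i$. Let $\theta=\varepsilon_1+\dots+\varepsilon_r-\varepsilon_0$. Define a possibly infinite dimensional monomorphic representation $\widehat M$ of $Q$ by putting $M$ at every vertex, the identity on $a_i$, and the action of $x_i$ on $b_i$. We claim that
\begin{equation}\label{betaeq}
\beta(M)=\sup\{r_\theta(V)\mid V\subseteq\widehat M\text{ finite dimensional}\}.
\end{equation}
The standard free resolution $0\to(K[F]\otimes_KM)^r\to K[F]\otimes_KM\to M\to0$ identifies $\Tor_1^{K[F]}(D,M)$ with the kernel of
\[
(D\otimes_KM)^r\to D\otimes_KM,\qquad(d_i\otimes m_i)_i\mapsto\sum_i(d_ix_i\otimes m_i-d_i\otimes x_im_i).
\]
Label $a_i$ by $x_i$ and $b_i$ by $1$. The cover of $Q$ is the subdivided Cayley tree of $F$, so this labelling is free. The kernel above is the directed union of the spaces $Z(V^-)$, where $V\subseteq\widehat M$ is finite dimensional and $V^-$ is obtained from $V$ by changing the sign of each $V_{b_i}$. Since $V$ and $V^-$ have the same subrepresentations, Proposition \ref{nullityprop} gives \eqref{betaeq}.

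The representation attached to $M\otimes_KM'$ is $\widehat M\otimes\widehat{M'}$. Each of its finite dimensional subrepresentations lies in $V\otimes V'$ for some finite dimensional $V\subseteq\widehat M$ and $V'\subseteq\widehat{M'}$. The theorem now follows from \eqref{betaeq} and Corollary \ref{maincor}.
\end{proof}

\begin{example}\label{shnceg}
For a subgroup $H\le F$, Shapiro's lemma identifies $\Tor_1^{K[F]}(D,K[F/H])$ with the kernel of a map $D^{\rk H}\to D$, which is surjective when $H\ne1$. So $\beta(K[F/H])=\rrk(H)$. Since
\[
K[F/H]\otimes_KK[F/H']\cong\bigoplus_{HgH'}K[F/(H\cap gH'g^{-1})],
\]
Theorem \ref{modulethm} for permutation modules is the Friedman--Mineyev inequality \eqref{shnceq}.
\end{example}

We end with a form of the inequality in which one of the two subgroups is replaced by a submodule. Recall that submodules of free modules over the group algebra of a free group are free \cite{Coh}.

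\begin{corollary}\label{idealcor}
Let $H\le F$ be a finitely generated subgroup, and $N\subseteq K[F]^d$ a finitely generated submodule. Then
\[
\rk_{K[H]}\bigl(N\cap K[H]^d\bigr)-d\le\rrk(H)\cdot\beta\bigl(K[F]^d/N\bigr).
\]
In particular, if $H\ne1$ and $N$ is a nonzero finitely generated left ideal of $K[F]$, then
\[
\rk_{K[H]}\bigl(N\cap K[H]\bigr)-1\le(\rk H-1)\bigl(\rk_{K[F]}N-1\bigr).
\]
\end{corollary}
\begin{proof}
Put $M=K[F]^d/N$ and $N_H=N\cap K[H]^d$. The $K[H]$-module $P=K[H]^d/N_H$ embeds in $M$. The space $\Tor_1^{K[H]}(D,P)$ is the kernel of a map $D^{\rk N_H}\to D^d$, so its dimension is at least $\rk N_H-d$. Because $K[H]$ is hereditary, this space embeds in
\[
\Tor_1^{K[H]}(D,M)\cong\Tor_1^{K[F]}\bigl(D,K[F]\otimes_{K[H]}M\bigr)\cong\Tor_1^{K[F]}\bigl(D,K[F/H]\otimes_KM\bigr).
\]
The last space has dimension at most $\rrk(H)\,\beta(M)$, by Theorem \ref{modulethm} and Example \ref{shnceg}. If $d=1$ and $N\ne0$, then $D^{\rk N}\to D$ is surjective, so $\beta(M)=\rk N-1$.
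\end{proof}

Shomroni \cite{Sho} bounds the rank of the same intersection under a finite dimensionality hypothesis, and notes that his bound fails without it. Corollary \ref{idealcor} needs no such hypothesis. Its right hand side involves $\beta(K[F]^d/N)$, which exceeds $\rk N-d$ exactly when $N$ does not span $D^d$.

\end{document}
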